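\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\tv}{\tilde v}
\newcommand{\tU}{\tilde U}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{\bf Localization, Eventual Smoothness, and Sharp Asymptotics\\ for a Thin Film Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study zero contact angle solutions of
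$$v_t=(xv-vv_{xxx})_x$$
with arbitrary initial data of finite energy. We show that moments of every order are propagated, and that solutions converge to the Smyth-Hill equilibrium at the optimal rate $e^{-t}$ in each polynomially weighted norm $\tn{\cdot}_{m,1}$ that is finite initially. We then prove that a solution becomes, in finite time, a single droplet that is smooth up to its contact points if and only if its initial datum has compact support. Such a solution has a complete asymptotic expansion, and differs by $O(e^{-15t})$ from a self-similar solution shifted in space and time. For data with a finite $k$th moment, the expansion holds to every order below $k/2$. Results of this kind were known only for small perturbations of the equilibrium. The main tool is a relative energy that compares a rough solution with a smooth one.
\end{abstract}

\centerline{Key words: thin-film equation, free boundary, relative energy, mass transportation}
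\centerline{Mathematics Subject Classification Numbers: 35B40, 35B65, 35K25, 35K65, 35R35}

\section{Introduction}

\subsection{The energy and the weighted norms}

The equation $u_t=-(uu_{xxx})_x$, with $u\ge0$ and $x\in\R$, models a thin layer of fluid in a Hele-Shaw cell. For $v(x,t)=e^tu(e^tx,(e^{5t}-1)/5)$ it reads
\begin{equation}\label{eq}
v_t+(vU)_x=0,\qquad U=v_{xxx}-x,\qquad v(\cdot,0)=v_0 .
\end{equation}
The mass $M=\int v$ is conserved. Using the symmetry $v\mapsto r^{-4}v(rx,t)$, we assume throughout that $M$ is the mass of the Smyth-Hill steady state \cite{SH}
$$\rho(x)=\tfrac1{24}(1-x^2)_+^2 .$$
The equation dissipates the energy $E[v]=\frac12\int(v_x^2+x^2v)$. An integration by parts gives
\begin{equation}\label{rel}
E[v|\rho]:=E[v]-E[\rho]=\frac12\int(v-\rho)_x^2+\int_{|x|>1}\Big(\frac{x^2}2-\frac16\Big)v .
\end{equation}
We shall often use the pointwise bound
\begin{equation}\label{sup}
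v(x)^{3/2}\le\frac32\Big(\int_x^\infty v\Big)^{1/2}\Big(\int_x^\infty v_x^2\Big)^{1/2}.
\end{equation}

Carrillo and Toscani \cite{CT} proved that $v\to\rho$ in $L^1$ at the rate $e^{-t}$. Matthes, McCann and Savar\'e \cite{MMS} proved that $E[v|\rho]$ decays like $e^{-2t}$ for solutions obtained from the minimizing movement scheme. To measure localization, Carlen and Ulusoy \cite{CU} considered
$$\tn{f}_{m,1}^2=\int(1+|x|^{2m})f^2+\int f_x^2,\qquad M_k(v)=\int|x|^kv .$$
Assuming $M_4(v_0)<\infty$, they showed that $M_4(v)$ stays bounded and that
\begin{equation}\label{old}
\tn{v-\rho}_{m,1}^2\le Ke^{-(2-m)t},\qquad 1\le m<2 .
\end{equation}
They left open whether any higher moment stays bounded.

\subsection{Higher order asymptotics}

Write $v=X\#\rho$ for the push-forward of $\rho$ under an increasing map $X$ on $[-1,1]$, so that $v(X(\xi))X'(\xi)=\rho(\xi)$. Shifting the self-similar solution in space and time gives the exact solutions
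\begin{equation}\label{exact}
X_{c,\beta}(\xi,t)=ce^{-t}+(1+\beta e^{-5t})^{1/5}\xi .
\end{equation}
They account for the first two eigenvalues $1,5,15,35,\dots$ of the linearized equation \cite{BW,MS}. In particular, the rate $e^{-t}$ is optimal in general, and $e^{-5t}$ is the best one can expect for centered data.

Gnann \cite{G} and Seis \cite{S} constructed smooth solutions near $\rho$, and Seis and Winkler \cite{SW} obtained their asymptotics to arbitrary order. These results are perturbative. In \cite{S,SW}, for instance, $\sqrt{v_0}$ must be close to $(1-x^2)/\sqrt{24}$ in the Lipschitz norm on its support. See \cite{GI} for a recent survey. Small energy does not imply such a condition, since it allows infinitely many small droplets near $x=\pm1$. For the porous medium equation, compactly supported solutions are known to become smooth eventually; see \cite{KKV} and the references there. The comparison principle available for that equation fails for (\ref{eq}), and to our knowledge neither eventual smoothness nor any exponential rate beyond the first eigenvalue has been proved for general data.

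\subsection{A relative energy, and how it yields smoothness}

Let $\tv$ be a smooth solution near $\rho$, supported on $[a(t),b(t)]$. In analogy with (\ref{rel}), consider
\begin{equation}\label{cE}
\cE=\int(v-\tv)_x^2+\mu,\qquad \mu=\int_{\R\setminus[a,b]}x^2v .
\end{equation}
We show that $\cE$ grows at most by a constant factor in unit time, however rough $v$ may be. This is in the spirit of the relative entropy method of Dafermos \cite{D}. It gives uniqueness when one of two solutions is smooth; in the recent uniqueness theorem \cite{TC}, by contrast, both solutions must have a prescribed structure at their contact points.

Both terms in (\ref{cE}) can then be reduced. Fluid outside $[a,b]$ drifts inward with speed about $1$, while $a$ and $b$ hardly move, so nearby droplets are quickly absorbed and $\mu$ becomes small. Inside $[a,b]$, the dissipation controls higher derivatives of $v-\tv$, so most of this difference can be removed by a smooth correction of $\tv$. We repeat these two steps on time intervals of length $2^{-j}$. After a finite total time $\cE$ vanishes, and $v$ is smooth.

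\subsection{Strong solutions}

We use the Bernis-Friedman notion of solution \cite{BF} with zero contact angle \cite{BBD}. No energy or entropy inequality is assumed.

\begin{defi}\label{def}
A {\em strong solution} of (\ref{eq}) is a continuous function $v\ge0$ on $\R\times[0,\infty)$, of mass $M$ at each time and with $E[v(t)]$ locally bounded, such that:
\begin{itemize}
\item[(a)] for almost every $t$, $v(t)\in H^2(\R)\cap H^3_{\rm loc}(\{v(t)>0\})$;
\item[(b)] with $U=v_{xxx}-x$ on $\{v>0\}$ and $U=0$ elsewhere, $\int_0^T\!\int vU^2<\infty$ for all $T$, and $v_t+(vU)_x=0$ in the sense of distributions.
\end{itemize}
\end{defi}

Strong solutions exist for all $v_0\geq 0$ of finite energy. Indeed, by \cite[Theorem 1.1]{MMS}, limits of the minimizing movement scheme lie in $C([0,\infty);L^1)\cap L^2_{\rm loc}([0,\infty);H^2)$ and satisfy $v_t+(\sigma_x-xv)_x=0$, where
$$\sigma=vv_{xx}-\tfrac12v_x^2=\tfrac12(v^2)_{xx}-\tfrac32v_x^2 .$$
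The scheme also bounds the energy and the $L^2$ norm in time of the Wasserstein speed. By \cite[Theorem 8.3.1]{AGS}, $v_t+(vU)_x=0$ for some $U$ with $\iint vU^2<\infty$. The two fluxes differ by a function of $t$, which is zero because their local averages vanish at infinity. On $\{v>0\}$ this gives $v\in H^3_{\rm loc}$ and $U=v_{xxx}-x$. Thus the solutions constructed in \cite{CU,MMS} are strong solutions.

Our first result extends (\ref{old}) to all $m$, with the optimal rate and under a hypothesis that is plainly necessary. It also answers the question about moments.

\begin{thm}\label{T1}
Let $v$ be a strong solution.
\begin{itemize}
\item[(i)] If $m\ge0$ and $\tn{v_0}_{m,1}<\infty$, then $\tn{v(t)-\rho}_{m,1}\le Ke^{-t}$ for all $t\ge0$.
\item[(ii)] If $k\ge2$ and $M_k(v_0)<\infty$, then $\int_{|x|\ge R}|x|^kv(t)\le Ke^{-\kappa t}$ for each $R>1$ and $\kappa<k$. In particular, $M_k(v(t))$ is bounded uniformly in $t$.
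\end{itemize}
The constants depend only on the parameters, $E[v_0]$, and the quantity assumed finite.
\end{thm}

The next theorem is our main result. From now on, $c=M^{-1}\int xv_0$ in (\ref{exact}) unless stated otherwise.

\begin{thm}\label{T2}
Let $v$ be a strong solution with $v_0$ supported in $[-R_0,R_0]$. There are a time $T$, depending only on $E[v_0]$ and $R_0$, and a function $X\in C^\infty([-1,1]\times[T,\infty))$ with $X'>0$, such that
$$v(t)=X(t)\#\rho\qquad\hbox{for all }t\ge T .$$
Thus $\{v(t)>0\}$ is one interval, its endpoints are smooth in $t$, and $\sqrt v$ is smooth up to them. There are polynomials $P_j(\xi,t)$ and a number $\beta$ such that, for all $J$ and $n$,
$$\Big\|X-\xi-\sum_{j=1}^Je^{-jt}P_j\Big\|_{C^n[-1,1]}=O(e^{-Jt}),\qquad \|X-X_{c,\beta}\|_{C^n[-1,1]}=O(e^{-15t}).$$
Conversely, if a strong solution has compact support at some time, then $v_0$ has compact support.
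\end{thm}

Without compact support, localization determines how much of the expansion survives.

\begin{thm}\label{T3}
Let $v$ be a strong solution with $M_k(v_0)<\infty$, $k\ge2$, and let $0<\lambda<k/2$. There are polynomials $P_j$ such that $X_\lambda=\xi+\sum_{1\le j\le\lambda}e^{-jt}P_j$ satisfies
$$\tn{v(t)-X_\lambda(t)\#\rho}_{k/2,1}=O(e^{-\lambda t})\qquad\hbox{as }t\to\infty .$$
If $\lambda\le15$, then $X_\lambda$ may be replaced by $X_{c,\beta}$ for some $\beta$. If $c=0$ and $\lambda\le5$, then
\begin{equation}\label{fast}
E[v(t)|\rho]=O(e^{-2\lambda t}).
\end{equation}
Conversely, for any strong solution, (\ref{fast}) implies $M_\kappa(v_0)<\infty$ for all $0\le\kappa<2\lambda$.
\end{thm}

So the threshold $k/2$ is sharp for the energy, up to the endpoint; we do not claim this for the norm. Nor do we prove uniqueness before the time $T$: the theorems apply to every strong solution. Theorem \ref{T1} is proved in the second section, and the other two in the fourth.

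\section{Dissipation and localization}

Constants $K$ may depend on $v_0$, and constants $C$ do not. We write $w=\sqrt v$, $D=\int vU^2$ and $D_0=\int vv_{xxx}^2$. Integrals involving $v_{xxx}$ or derivatives of $w$ are over $\{v>0\}$. Note that $D_0\le2D+2M_2(v)$ is locally integrable in time.

The first lemma contains inequalities of Bernis \cite{B1}, which we need for functions with zeros.

\begin{lm}\label{bernis}
At any time at which {\rm(a)} holds and $D_0<\infty$, $\sigma$ is absolutely continuous, vanishes on $\{v=0\}$ and at infinity, and satisfies $\sigma_x=vv_{xxx}$. On $\{v>0\}$, $\sigma=2w^3w_{xx}$. Moreover,
\begin{equation}\label{ber}
\int\big(w_x^6+w_x^2v_{xx}^2\big)\le CD_0 .
\end{equation}
\end{lm}

\pf Let $(a,b)$ be a component of $\{v>0\}$. There $\sigma_x=vv_{xxx}\in L^1$, so $\sigma$ has a limit at $b$. If $b=\infty$, the limit is zero since $\sigma\in L^2$. If $b<\infty$, put $d=b-x$. Then $v=o(d)$ and $v_x\to0$, so a nonzero limit would give $|v_{xx}|\ge1/d$ near $b$, which is impossible. The same holds at $a$, and the assertions about $\sigma$ follow.

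On $(a,b)$, let $q=w^{1/5}w_x$ and $B=\sigma w_x^3/w+\frac25ww_x^5$. Then
$$B=\tfrac12w^{6/5}(q^4)_x,\qquad B_x=6w^2w_x^2w_{xx}^2+\tfrac25w_x^6+wv_{xxx}w_x^3 .$$
We claim that $B\le0$ along a sequence tending to $b$. Otherwise $q^4$ increases strictly near $b$. Since $w\to0$, this forces $(w^{6/5})_x\le-\gamma<0$ near $b$. Hence $b<\infty$, $w$ is decreasing, and $w\ge(\gamma d)^{5/6}$. By the Schwarz inequality, $\sigma=-\int_x^bvv_{xxx}=o(wd^{1/2})$, so $w_{xx}=o(d^{-7/6})$. Integrating twice gives $w=o(d^{5/6})$, a contradiction.

By reflection, $B\ge0$ along a sequence tending to $a$. Integrate $B_x$ between the two sequences and use Young's inequality. Since $v_{xx}=2w_x^2+2ww_{xx}$, summing over components gives (\ref{ber}). \qed

\begin{lm}\label{energy}
For every strong solution, $E[v(t)]$ is absolutely continuous, $\ddt E[v]=-D$, and
$$E[v(t)|\rho]\le e^{-2t}E[v_0|\rho].$$
\end{lm}

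\pf Take $F$ smooth, with $F=0$ on $[0,\eps]$, $F'=1$ on $[2\eps,\infty)$ and $|F^{(i)}|\le C\eps^{1-i}$ for $1\le i\le3$. By (\ref{ber}), $y=F(v)\in L^2(0,T;H^3)$, while $y_t=-F'(v)(vU)_x\in L^2(0,T;H^{-1})$. Therefore $\int y_x^2$ is absolutely continuous, and
$$\ddt\frac12\int y_x^2=-\int vU\big(F'^2v_{xxx}+4F'F''v_xv_{xx}+(F'F'')'v_x^3\big).$$
The last two terms in the integrand are bounded by $Cw|U|(|w_xv_{xx}|+|w_x|^3)$ and are supported in $\{\eps\le v\le2\eps\}$. By dominated convergence, $\ddt\frac12\int v_x^2=-\int vUv_{xxx}$. Adding $\ddt\frac12\int x^2v=\int xvU$ gives the identity.

For the decay we use the algebra of \cite{CT,MMS}. Put
$$V=x+\sqrt6\,w_x,\qquad I=\int vV^2,\qquad H[v]=\int\Big(\frac{x^2}2v+\frac{2\sqrt6}3v^{3/2}\Big).$$
Expanding the square gives $I+H=3E$, and $I=0$ at $\rho$. The entropy-entropy dissipation inequality \cite{O,CT} states that $H[v]-H[\rho]\le I/2$. Hence $2E[v|\rho]\le I$.

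Next, $v(U+V)=S_x$, where $S=\sigma+\frac{\sqrt6}3w^3=\frac{\sqrt6}3w^3V_x$. By the Schwarz inequality, $S=O(d^{1/2})$ at distance $d$ from a finite endpoint of a component of $\{v>0\}$, and $S=o(1/|x|)$ at infinity. By (\ref{ber}), $SV$ therefore tends to zero along a sequence at each endpoint. Thus $\int v(U+V)V=-\int SV_x\le0$, which gives $I\le\sqrt{DI}$. So $2E[v|\rho]\le D$. \qed

\medskip
Together with (\ref{rel}) and (\ref{sup}), this gives
\begin{equation}\label{basic}
\|(v-\rho)_x\|_2^2+\|v-\rho\|_\infty^2+\int_{|x|\ge1}x^2v\le Ke^{-2t}.
\end{equation}
Let $\phi(x,t)$ be smooth, with $\phi_x,\dots,\phi_{xxxx}$ bounded and $\phi_t=O(1+|x|)$. Since $vU=\sigma_x-xv$,
\begin{equation}\label{L1}
\ddt\int\phi v-\int(\phi_t-x\phi_x)v=\int\Big(\frac32\phi_{xx}v_x^2-\frac12\phi_{xxxx}v^2\Big)=\int\Big(\frac14\phi_{xxxx}v^2-\frac32\phi_{xx}vv_{xx}\Big).
\end{equation}
The term with $v_{xx}$ is controlled by the following local $L^2$ estimate.

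\begin{lm}\label{local}
Let $\zeta,L\ge0$ be smooth and bounded, with $\zeta_t$ and $x\zeta_x$ bounded, and suppose that $|\zeta_x|\le L$, $|\zeta\zeta_{xx}|\le L^2$ and $|\zeta L_x|\le L^2$. Then $\phi=\zeta^4$ satisfies
$$\ddt\int\phi v^2+\int\phi vv_{xx}^2\le\int(\phi_t+\phi-x\phi_x)v^2+C\int_{\{\zeta>0\}}L^4v^3 .$$
\end{lm}

\pf The chain rule applies because $v\in L^2(0,T;H^1)$ and $v_t\in L^2(0,T;H^{-1})$. It gives
$$\ddt\int\phi v^2=\int(\phi_t+\phi-x\phi_x)v^2-2\int(\phi v)_{xx}\sigma .$$
Integrating by parts,
$$\int(\phi v)_{xx}\sigma=\int\Big(\phi vv_{xx}^2+\frac{11}3\phi_xvv_xv_{xx}+\phi_{xx}v^2v_{xx}+\frac13\phi_{xx}vv_x^2\Big).$$
Let $A=\int\phi vv_{xx}^2$, $B=\int L^2\zeta^2vv_x^2$ and $G=\int_{\{\zeta>0\}}L^4v^3$. The last three terms are bounded by $C(\sqrt{AB}+\sqrt{AG}+B)$. Also,
$$B=-\frac12\int L^2\zeta^2v^2v_{xx}-\int L\zeta(L\zeta)_xv^2v_x\le\frac12\sqrt{AG}+2\sqrt{BG},$$
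so $B\le\sqrt{AG}+4G$. Young's inequality completes the proof. \qed

\medskip
Finite speed of propagation is due to Bernis \cite{B2}. We need a quantitative form, which we derive, as in \cite{DGG}, from Stampacchia's lemma: if $A\geq0$ is nonincreasing on $[r,\infty)$ and $A(y+\ell)\le K\ell^{-4}A(y)^{1+\gamma}$ for all $y\ge r$, $\ell>0$, with $\gamma>0$, then $A$ vanishes at $r+K'A(r)^{\gamma/4}$, where $K'=K'(K,\gamma)$.

\begin{lm}\label{speed}
Let $t_0<t_1\le t_0+1$ and $r>0$, and set $A(y)=\sup_{t_0\le t\le t_1}\int_{ye^{t_1-t}}^\infty v^2$. If $v(x,t_0)=0$ for $x\ge re^{t_1-t_0}$, then $v(x,t_1)=0$ for $x\ge r+KA(r)^{1/16}$. Here $K$ depends only on an upper bound for $E[v(t_0)]$.
\end{lm}

\pf For $y\ge r$, apply Lemma \ref{local} with $\zeta=\chi((xe^{t-t_1}-y)/\ell)$ and $L=C/\ell$, where $\chi$ rises from $0$ to $1$ on $[0,1]$. Then $\phi_t=x\phi_x$. On $\{\zeta>0\}$ we have $v^2\le2A(y)^{1/2}\|v_x\|_2$. Hence $A(y+\ell)\le K\ell^{-4}A(y)^{5/4}$. \qed

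\medskip
\noindent{\bf Proof of Theorem \ref{T1}:} Let $k\ge0$ and $1\le R_1<R_2<R_3$. Let $\chi_i$ be an even cutoff rising monotonically from $0$ to $1$ as $|x|$ crosses $[R_i,R_{i+1}]$, and put $\phi_i=\chi_i^4|x|^k$ for $i=1,2$. Then
$$x\phi_i'\ge k\phi_i,\qquad|\phi_2''|\le C\sqrt{\phi_1\phi_2},\qquad|\phi_2''''|\le C\phi_1 .$$
Lemma \ref{local}, with $L=C|x|^{k/4}$ for $|x|\geq1$, and (\ref{L1}) give, for any $\eps>0$,
\begin{align}
\ddt\int\phi_1v^2+\int\phi_1vv_{xx}^2&\le(1-k)\int\phi_1v^2+C\int_{|x|\ge R_1}|x|^kv^3,\label{w2}\\
\ddt\int\phi_2v&\le(\eps-k)\int\phi_2v+C_\eps\int\phi_1vv_{xx}^2+C\int\phi_1v^2.\label{w1}
\end{align}
To justify the use of unbounded weights, first replace $|x|$ by $|x|/(1+|x|/n)$. The same inequalities hold uniformly in $n$, with the coefficient $k$ replaced by $k/(1+|x|/n)$. Gronwall's inequality then bounds the quantities $Q$ and $S$ below locally in time, and we may let $n\to\infty$.

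(i) Take $k=2m$, $R_1=1$, $R_2=2$ and $Q=\int\phi_1v^2$. By (\ref{basic}), it suffices to show $Q\le Ke^{-2t}$. From (\ref{w2}) and (\ref{basic}),
$$Q'\le(1-k+Ke^{-t})Q+Ke^{-4t}.$$
This settles the case $k\ge3$. Let $k<3$. For $x\ge1$, (\ref{ber}) and H\"older's inequality give
$$v(x)^{4/3}\le\frac83\int_x^\infty w^{5/3}|w_x|\le Kx^{-5/3}D_0^{1/6},$$
and similarly for $x\le-1$. So $|x|v\le KD_0^{1/8}$ for $|x|\ge1$, and $Q\le KD_0^{1/8}e^{-2t}$. Every unit time interval contains a time at which $D_0\le K$. The differential inequality carries the resulting bound forward.

(ii) Put $S=\int\phi_2v+C_\eps\int\phi_1v^2$. Since $v\le Ke^{-t}$ for $|x|\ge1$, (\ref{w2}) and (\ref{w1}) give
$$S'\le(\eps-k)S+Ke^{-t}\Big(S+\int_{|x|\ge R_1}v\Big).$$
Thus, if $\int_{|x|\ge R_1}v=O(e^{-\kappa t})$, then $\int_{|x|\ge R_3}|x|^kv=O(e^{-\kappa't})$ for every $\kappa'<\min(k,\kappa+1)$. Start from $R_1=1$, $\kappa=2$, and repeat finitely many times with radii less than $R$. \qed

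\section{Mass transportation and regular solutions}

We now collect what we need about smooth solutions near $\rho$. The existence theory is close to that in \cite{G,GI}, and we include a short proof in the norms used later.

Write $X=\xi+Y$, and let primes denote $\xi$ derivatives. The density $X\#\rho$ solves (\ref{eq}) if
\begin{equation}\label{lag}
X_t=\Big(\frac1{X'}\partial_\xi\Big)^3\frac\rho{X'}-X,\qquad\hbox{that is,}\qquad Y_t+\cL Y=N(Y),
\end{equation}
where $\cL Y=(\rho Y)''''$ and $N$ vanishes to second order. The operator $\cL$ is symmetric in $L^2(\rho)$ and preserves the degree of polynomials. Its eigenfunctions are therefore the Gegenbauer polynomials $\psi_n$ for the weight $\omega^2$, where $\omega=1-\xi^2$, and its eigenvalues are $\lambda_n=\binom{n+4}4$.

Let $\cH^s$ be the space with norm $\|Y\|_s=\|\cL^{s/4}Y\|_{L^2(\rho)}$. The $\psi_n$ are the zonal harmonics on $S^6$, so $\cH^s$ consists of the zonal functions in $H^s(S^6)$. For $s\ge4$ it is an algebra contained in $C^0$. For integer $s$, orthogonality of the $\psi_n^{(j)}$ for the weight $\omega^{2+j}$ gives
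$$\|Y\|_s^2\simeq\sum_{j\le s}\int_{-1}^1\omega^{2+j}|Y^{(j)}|^2 .$$
Hardy's inequality then shows that $\partial_\xi$ maps $\cH^{s+2}$ to $\cH^s$. So does $\omega\partial_\xi^2=\Delta_{S^6}+6\xi\partial_\xi$. In particular, $\cH^{2n+4}\subset C^n[-1,1]$.

Fix an integer $s\ge40$; constants may depend on it. Since $\rho=\omega^2/24$, expanding (\ref{lag}) gives
$$N(Y)=G_1Y'+G_2Y''+G_3\,\omega Y'''+G_4\,\omega^2Y'''' ,$$
where the $G_i$ are polynomials in $\xi$, $Y'$, $(1+Y')^{-1}$ and $\omega Y''$ that vanish at $Y=0$. Hence
\begin{equation}\label{quasi}
N(Y)=A(Y)Y,\qquad A(0)=0,
\end{equation}
with $A$ analytic from a ball in $\cH^s$ to the bounded operators from $\cH^{s+2}$ to $\cH^{s-2}$.

For small $Y$, the density $X\#\rho$ is bounded in $C^{1,1}(\R)$, and its value and slope at $X(\xi)$ are smooth functions of $(\xi,Y',Y'')$. It follows that
\begin{equation}\label{lip}
\|(\xi+Y)\#\rho-(\xi+Z)\#\rho\|_{W^{1,\infty}}\le C\|Y-Z\|_s .
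\end{equation}

\begin{lm}\label{smooth}
There is $\eps_*>0$ such that, for $\|Y_0\|_s\le\eps_*$, (\ref{lag}) has a solution with $Y(0)=Y_0$ whose norm in $L^2(0,\infty;\cH^{s+2})\cap H^1(0,\infty;\cH^{s-2})$ is at most $C\|Y_0\|_s$. It satisfies $\|Y(t)\|_s\le e^{-t/2}\|Y_0\|_s$ and belongs to $C^\infty([-1,1]\times(0,\infty))$.
\end{lm}

We call these the {\em regular solutions}.

\medskip
\pf By eigenfunction expansion, $Y\mapsto(Y_t+\cL Y,Y(0))$ is an isomorphism from the stated space onto $L^2(0,\infty;\cH^{s-2})\times\cH^s$, and that space embeds in $C_b([0,\infty);\cH^s)$. Existence follows from (\ref{quasi}) and the implicit function theorem. The decay follows from
$$\frac12\ddt\|Y\|_s^2+\|Y\|_{s+2}^2\le C\|Y\|_s\|Y\|_{s+2}^2 .$$

For smoothness we use Angenent's parameter argument \cite{A2}. The function $Y(\nu t)$ solves $Y_t+\nu\cL Y=\nu N(Y)$, so it depends analytically on $\nu$ near $1$. Hence $Y$ is a smooth function of $t>0$ with values in $\cH^s$. Now put $q=(X')^{-3/2}$. Computing $\sigma\circ X$ in terms of $q$, and using $(\sigma\circ X)'=\rho(X+X_t)$, we find
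$$\frac23(\rho^2q')'=\frac{\omega^3}{144}q+q^{-5/3}\int_{-1}^\xi\rho(X+X_t).$$
The maps $f\mapsto(1+\xi)^{-i-1}\int_{-1}^\xi(1+y)^if(y)\,{\rm d}y$ are bounded on $C^n[-1,0]$. Apply them with $i=2$ and $i=3$. If $X$ is smooth in $t$ with values in $C^{n+1}$, then $q'$ is smooth in $t$ with values in $C^n[-1,0]$, and by symmetry in $C^n[0,1]$. So $X$ is smooth in $t$ with values in $C^{n+2}$, and we conclude by induction. \qed

\medskip
The expansion below is of the type found in \cite{A1,SW}. We allow small jumps in time.

\begin{lm}\label{expand}
Let $Y$ be a regular solution on each interval $[t_j,t_{j+1})$, where $t_{j+1}-t_j\ge1/2$. Suppose that its jump at $t_j$ is $O(e^{-\Lambda t_j})$ in $\cH^s$, with $\Lambda>1/2$. For each $0<\lambda<\Lambda$ there are polynomials $P_j$ with
$$\Big\|Y-\sum_{1\le j\le\lambda}e^{-jt}P_j\Big\|_s=O(e^{-\lambda t}).$$
If also $\lambda\le15$, then $\|\xi+Y-X_{c,\beta}\|_s=O(e^{-\lambda t})$ for some real $c$ and $\beta$.
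\end{lm}

\pf Write $W=O_\lambda$ if $\sup_{[t,t+1]}\|W\|_s+\|W\|_{L^2(t,t+1;\cH^{s+2})}=O(e^{-\lambda t})$. By Lemma \ref{smooth}, $Y=O_{1/2}$. We use two facts.

First, if $Z=O_{1/2}$ and $Y-Z=O_\lambda$, then by (\ref{quasi}), $N(Y)-N(Z)$ is $O(e^{-(\lambda+1/2)t})$ in $L^2(t,t+1;\cH^{s-2})$. Second, let $\lambda'<\Lambda$ be a noninteger. Suppose that $W$ has the same jumps as $Y$, and that between them $W_t+\cL W$ is $O(e^{-\lambda't})$ in that norm. Then Duhamel's formula, integrated from $t=\infty$ for the modes with $\lambda_n<\lambda'$, gives
\begin{equation}\label{duh}
W=\sum_{\lambda_n<\lambda'}c_ne^{-\lambda_nt}\psi_n+O_{\lambda'} .
\end{equation}

Call a finite sum of terms $e^{-jt}P_j(\xi,t)$, with integers $j\ge1$, {\em elementary}. Suppose that $Y-Z=O_\lambda$ with $Z$ elementary, as holds for $\lambda=1/2$ and $Z=0$. Let $\lambda'\le\lambda+1/2$ be a noninteger less than $\Lambda$. By Taylor's formula, $N(Z)=f+O_{\lambda'}$ with $f$ elementary. The equation $W_t+\cL W=f$ has an elementary solution $Z_1$, found mode by mode. Applying (\ref{duh}) to $Y-Z_1$ shows that $Y$ is elementary up to $O_{\lambda'}$. Iteration proves the first claim.

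For the second, apply (\ref{duh}) repeatedly to $W=\xi+Y-X_{c,\beta}$, noting that $X_{c,\beta}$ solves (\ref{lag}) for large $t$. The decay exponent of $W$ improves until it reaches $\Lambda$ or meets an eigenvalue with $c_n\ne0$. The term $c_0e^{-t}\psi_0$ is removed by adjusting $c$, and then $c_1e^{-5t}\psi_1$ is removed by adjusting $\beta$. The next eigenvalue is $15$. \qed

\section{Comparison with regular solutions}

In the five lemmas of this section, $v$ is a strong solution with $E[v|\rho]\le1$, which by Lemma \ref{energy} holds after a finite time. Given a regular solution $Y$, put
$$\tv=X\#\rho,\qquad[a,b]=X([-1,1]),\qquad\Omega=\R\setminus[a,b],\qquad z=v-\tv .$$
Define $\mu$ and $\cE=\cE[v|Y]$ by (\ref{cE}), and let $d(x)$ be the distance from $x$ to $\{a,b\}$. By (\ref{sup}),
\begin{equation}\label{zsup}
\|z\|_\infty\le C\cE^{1/2}.
\end{equation}

On $[a,b]$ the pressure $\pi=x^2/2-\tv_{xx}$ is close to its equilibrium value $1/6$. Extend $\pi-1/6$ past each endpoint by its Taylor polynomial of degree four, multiplied by a fixed cutoff that equals $1$ on $[-2,2]$. Since $s\ge40$,
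$$\|\pi-1/6\|_{C^4(\R)}+\|\pi_t\|_\infty\le C\eps_* .$$
Put $\tU=-\pi_x$. This is compactly supported and equals $\tv_{xxx}-x$ on $[a,b]$. Finally, set
$$\cD=\int v(U-\tU)^2,\qquad\delta=(\cE+\cD)^{1/2}.$$
We take $\eps_*$ so small that $|a+1|$, $|b-1|$, $|a_t|$, $|b_t|$ and $|\pi-1/6|$ are at most $1/100$. We may also assume that on $[a,b]$, $\tv\simeq d^2$, and that $\tv_{xx}\ge1/4$ where $d\le1/20$.

\begin{lm}\label{stab}
For any $t_0$,
$$\sup_{[t_0,t_0+1]}\cE+\int_{t_0}^{t_0+1}\cD\,{\rm d}t\le C\cE(t_0).$$
\end{lm}

\pf An integration by parts gives
$$\mathcal R:=E[v]-E[\tv]-\int\pi z=\frac12\int z_x^2+\int_\Omega\Big(\frac{x^2}2-\pi\Big)v\simeq\cE .$$
By Lemma \ref{energy} and the equations for $v$ and $\tv$,
$$\ddt\mathcal R=-\int vU^2+\int vU\tU-\int\pi_tz=-\cD-\int vU\tU+\int v\tU^2-\int\pi_tz .$$
Let $Q(f)=\int(\frac32\tU_xf_x^2-\frac12\tU_{xxx}f^2-x\tU f)$. Since $vU=\sigma_x-xv$, we have $\int vU\tU=Q(v)$, and likewise $\int\tv\tU^2=Q(\tv)$. Expanding $Q(\tv+z)$ yields
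$$\ddt\mathcal R+\cD=\int\Big(\frac12\tU_{xxx}z^2-\frac32\tU_xz_x^2\Big)+\int z\Big[3(\tU_x\tv_x)_x+\tU_{xxx}\tv+(x+\tU)\tU-\pi_t\Big].$$
On $(a,b)$ we have $\pi_t=(\tv\tU)_{xxx}$ and $x+\tU=\tv_{xxx}$, so the bracket vanishes. On $\Omega$ the bracket is bounded and $z=v$. By (\ref{zsup}), the right side is at most $C\cE$, and Gronwall's inequality applies. \qed

\medskip
Next we describe $v$ near the contact points of $\tv$, at a fixed time at which Lemma \ref{bernis} applies.

\begin{lm}\label{front}
There is $\delta_0>0$ such that, if $\delta\le\delta_0$, then
$$\|z_x\|_\infty\le C\delta,\qquad v(a)+v(b)\le C\delta^2,\qquad\min\{\sigma(a),\sigma(b)\}\ge-C\delta^{5/2},$$
and $|z_{xx}|\le C\delta d^{-1/2}$ at the points of $(a,b)$ with $d\ge C\delta$.
\end{lm}

\pf We may assume $\delta>0$, and by symmetry we consider only $x\ge0$. Let $m(x)=\int_x^\infty v$. Since $\sigma_x=v(U-\tU)+v(\tU+x)$,
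\begin{equation}\label{stress}
|\sigma(x)|\le\sqrt{m(x)\cD}+C(m(x)+\mu)\le C(m(x)+\delta^2).
\end{equation}

{\em Step 1: $|z|\le\tv/2$ on $[0,b-\Gamma\delta]$ for a large constant $\Gamma$.} We shall choose $\ell_0\le1/20$ and $\Gamma\geq1$, and then $\delta_0$. By (\ref{zsup}), the inequality holds on $[0,b-\ell_0]$ if $\delta_0$ is small. Suppose it holds on $[0,b-\ell]$, where $\Gamma\delta\le\ell\le\ell_0$. There $z_{xxx}=U-\tU$, so $\int_0^{b-\ell}(b-x)^2z_{xxx}^2\le C\delta^2$. Interpolation on $[0,1/2]$ gives $|z_x(0)|+|z_{xx}(0)|\le C\delta$. Hence
\begin{equation}\label{inner}
|z_{xx}|\le C\delta(b-x)^{-1/2},\qquad|z_x|\le C\delta\qquad\hbox{on }[0,b-\ell],
\end{equation}
with $C$ independent of $\ell_0$ and $\Gamma$. In particular, $v_{xx}(b-\ell)\ge1/8$.

On $[b-\ell,b]$ we have $v\le C\ell^2+\sqrt\ell\,\delta$, so $m(b-\ell)\le C(\ell^3+\delta^2)$. By (\ref{stress}), $|\sigma(b-\ell)|\le C(\ell^3+\delta^2)$. The corresponding quantity $\tilde\sigma$ for $\tv$ is $O(\ell^3)$ at this point. The identity
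$$zv_{xx}=\sigma-\tilde\sigma-\tv z_{xx}+\tv_xz_x+\tfrac12z_x^2$$
now gives $|z(b-\ell)|\le C(\ell^3+\ell\delta)\le C(\ell_0+1/\Gamma)\ell^2$. This is at most $\tv(b-\ell)/4$ if $\ell_0$ is small and $\Gamma$ is large. By continuity, Step 1 and (\ref{inner}) hold down to $\ell=\Gamma\delta$.

{\em Step 2: the outer region.} Let $x_1=b-\Gamma\delta$, and allow constants to depend on $\Gamma$. If $\Gamma$ was chosen large enough, then
$$v(x_1)\simeq\delta^2,\qquad-C\delta\le v_x(x_1)\le-\delta .$$
By (\ref{stress}), $|\sigma|\le C\delta^2$ on $[x_1,\infty)$. The function $v_x$ is continuous and vanishes at infinity. If $|v_x|$ attains its maximum over $[x_1,\infty)$ at an interior point, then $v>0$ and $v_{xx}=0$ there, so $v_x^2=-2\sigma$. In either case $|v_x|\le C\delta$ on $[x_1,\infty)$. This proves the bounds on $z_x$ and $v(b)$.

{\em Step 3: the sign of $\sigma$.} Where $\sigma<0$, $w$ is positive and concave. But $w(x_1)\le C\delta$ and $w_x(x_1)\le-1/C$, so $w$ cannot remain positive and concave on $[x_1,x_1+C'\delta]$ if $C'$ is large. Hence $\sigma(x_2)\ge0$ at some point $x_2$ of that interval. By Step 2, the mass between $x_2$ and $b$ is at most $C\delta^3$. Therefore $|\sigma(b)-\sigma(x_2)|\le C(\delta^{3/2}\cD^{1/2}+\delta^3)\le C\delta^{5/2}$. \qed

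\medskip
The lower bound on $\sigma$ says that the main droplet exerts almost no outward force on the fluid in $\Omega$. Consequently that fluid is absorbed.

\begin{lm}\label{absorb}
Let $J=\int_\Omega d\,v$. For almost every $t$,
$$\ddt J+\frac12\int_\Omega|x|v\le C\cE^{1/6}\delta^2 .$$
\end{lm}

\pf Testing (\ref{eq}) with the Lipschitz function $(x-b(t))_+$ gives
$$\ddt\int_b^\infty(x-b)v=\int_b^\infty v(U-b_t)=-\sigma(b)-\int_b^\infty(x+b_t)v ,$$
and $x+b_t\ge x/2$ for $x\ge b$. By the first inequality in (\ref{stress}), $|\sigma(b)|\le C\cE^{1/2}\delta$. This suffices if $\delta>\delta_0$, since $\cE\le C$. If $\delta\le\delta_0$, Lemma \ref{front} gives
$$-\sigma(b)\le C(\delta^{5/2})^{2/3}(\cE^{1/2}\delta)^{1/3}=C\cE^{1/6}\delta^2 .$$
The left endpoint is treated in the same way. \qed

\medskip
We now correct $\tv$ in the interior, again at a fixed time. Put $N=4s+5$.

\begin{lm}\label{correct}
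If $\eta>0$ is sufficiently small and $\delta\le\eta^7$, there is $\hat Y\in\cH^s$ with $\hat Y(\pm1)=Y(\pm1)$ and
$$\|\hat Y-Y\|_s\le C\eta^{1-N}\delta,\qquad\cE[v|\hat Y]\le C(\eta\delta^2+\mu/\eta).$$
\end{lm}

\pf Let $Z(x)=\int_a^xz$ on $[a,b]$. Since $v$ and $\tv$ have equal mass, $|Z(b)|\le C\delta^2$. By Lemma \ref{front},
$$|Z^{(i)}|\le C\delta(d+\eta)^{2-i}$$
for $i\le2$, and also for $i=3$ where $d\ge\eta$. Let $\chi$ be a cutoff at scale $\eta$, vanishing for $d\le2\eta$ and equal to $1$ for $d\ge3\eta$. Put $\varphi_0=-\chi Z/\tv$, extended by zero. Then
$$\int_a^b\big((1-\chi)Z\big)_{xx}^2\le C\eta\delta^2,\qquad\|\varphi_0\|_{C^3}\le C\delta\eta^{-3}.$$
Let $\varphi$ be the mollification of $\varphi_0$ at scale $\eta^4$. It is compactly supported in $(a,b)$, and
$$\|\varphi-\varphi_0\|_{C^2}\le C\delta\eta,\qquad\|\varphi\|_{C^{s+1}}\le C\delta\eta^{-4s-4}.$$
Define $\hat Y=Y+\varphi\circ X$. The bound on $\|\hat Y-Y\|_s$ is the usual composition estimate in $H^s(S^6)$.

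The new density $\hat v$ satisfies $\hat v(x+\varphi)(1+\varphi_x)=\tv(x)$. By Taylor's formula,
$$\|\hat v-\tv+(\tv\varphi)_x\|_{C^1[a,b]}\le C\|\varphi\|_{C^3}^2\le C\delta^2\eta^{-6}\le C\delta\eta .$$
Thus $v-\hat v=((1-\chi)Z)_x+O(\delta\eta)$ in $C^1[a,b]$, and $\int_a^b(v-\hat v)_x^2\le C\eta\delta^2$.

It remains to estimate $\int_\Omega v_x^2$. Integrating $\sigma=(vv_x)_x-\frac32v_x^2$ and using Lemma \ref{front},
$$\frac32\int_b^\infty v_x^2=-vv_x(b)+\int_b^\infty(x-b)v(U+x)\le C(\delta^3+\delta\sqrt\mu+\mu).$$
The same holds to the left of $a$. Since $2\delta\sqrt\mu\le\eta\delta^2+\mu/\eta$, the lemma follows. \qed

\medskip
Combining these lemmas gives the step that we shall iterate.

\begin{lm}\label{step}
There are $C_*,\eta_*>0$ with the following property. Let $0<\tau\le1$, $0<\eta\le\eta_*$ and $0<\eps\le\eta^N\sqrt\tau$. Suppose that $\|Y(t_0)\|_s\le\eps_*/2$ and $\cE(t_0)\le\eps^2$. Put
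$$I=[t_0+\tau/2,t_0+\tau],\qquad\cT=\sup_{t\in I}\int_{\Omega\cap\{d>\eta^2\}}x^2v .$$
Then there are $t_1\in I$ and $\hat Y$, with $\hat Y(\pm1)=Y(\pm1,t_1)$, such that
$$\|\hat Y-Y(t_1)\|_s\le C_*\eta^{1-N}\frac\eps{\sqrt\tau}\le C_*\eta,\qquad\cE[v(t_1)|\hat Y]\le\frac{C_*}\tau\Big(\eta\eps^2+\frac\cT\eta\Big).$$
\end{lm}

\pf By Lemma \ref{stab}, $\sup_I\cE+\int_I\delta^2\le C\eps^2$. On $I$ we have $J\le C(\eta^2\eps^2+\cT)$ and $\mu\le2\int_\Omega|x|v+\cT$. Since $\eps^{1/3}\le\eta^2$, Lemma \ref{absorb} gives $\int_I\mu\le C(\eta^2\eps^2+\cT)$. By Chebyshev's inequality there is $t_1\in I$ at which Lemma \ref{bernis} applies and
$$\delta^2\le C\eps^2/\tau,\qquad\mu\le C(\eta^2\eps^2+\cT)/\tau .$$
Then $\delta\le C\eta^N\le\eta^7$, and we apply Lemma \ref{correct}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{T2}:} Let $R(t)$ be the least $R\ge1$ with ${\rm supp}\,v(t)\subset[-R,R]$. By Lemma \ref{speed}, its reflection, and (\ref{basic}),
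$$R(n+1)\le\max\{1,R(n)/e\}+Ke^{-n/8}.$$
So $R(n)\to1$, at a rate controlled by $E[v_0]$ and $R_0$.

Set
$$\tau_j=2^{-j},\qquad\eta_j=\theta2^{-j},\qquad\eps_j=\eps_02^{-(N+1)j}.$$
Fix $\theta\le\min\{\eta_*,1/5\}$ with $C_*\theta\le4^{-N-1}$ and $2C_*\theta\le\eps_*/2$. We shall take $\eps_0\le\theta^N$, so that $\eps_j\le\eta_j^N\sqrt{\tau_j}$. We construct times $t_j$ and functions $Y_j$ such that
\begin{equation}\label{ind}
\|Y_j\|_s\le C_*\sum_{i<j}\eta_i,\qquad\cE[v(t_j)|Y_j]\le\eps_j^2,\qquad{\rm supp}\,v(t_j)\subset\Big[a_j-\frac{\tau_j}{10},b_j+\frac{\tau_j}{10}\Big],
\end{equation}
where $[a_j,b_j]$ is the range of $\xi+Y_j$. For $j=0$, take $Y_0=0$ and a large integer $t_0$ with $E[v(t_0)|\rho]\le\eps_0^2/3$ and $R(t_0)\le11/10$.

Given (\ref{ind}), let $Y$ be the regular solution with $Y(t_j)=Y_j$. Fix $t\in[t_j+\tau_j/2,t_j+\tau_j]$. For $t_j\le t'\le t$,
$$b(t)e^{t-t'}\ge b(t')+(t-t')/2 .$$
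So this curve lies in the closure of $\Omega$, and at $t'=t_j$ it lies to the right of the support of $v$. Lemma \ref{speed} applies with $r=b(t)$, and $A(r)\le C\eps_j^2$ by Lemma \ref{stab}. The same holds on the left. Therefore ${\rm supp}\,v(t)$ is within $C\eps_j^{1/8}$ of $[a(t),b(t)]$.

If $\eps_0$ is small enough, then $C\eps_j^{1/8}\le\eta_j^2\le\tau_{j+1}/10$ for all $j$. Thus $\cT=0$ in Lemma \ref{step}. That lemma provides $t_{j+1}\le t_j+\tau_j$ and $Y_{j+1}=\hat Y$ with
$$\cE[v(t_{j+1})|Y_{j+1}]\le C_*\theta\eps_j^2\le\eps_{j+1}^2 .$$
The correction does not move the endpoints, so (\ref{ind}) holds for $j+1$.

The times $t_j$ increase to some $t_\infty\le t_0+2$. A subsequence of $Y_j$ converges in $C^2$ to some $Y_\infty$ with $\|Y_\infty\|_s\le\eps_*/2$. By (\ref{zsup}) and the continuity of $v$,
$$v(t_\infty)=(\xi+Y_\infty)\#\rho .$$
By Lemma \ref{stab}, $v$ coincides from then on with the density of the regular solution starting from $Y_\infty$. Taking $s=40$ and $T=t_0+3$, Lemma \ref{smooth} gives the first assertion.

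The argument works for every $s\ge40$, and the increasing map $X$ is determined by $v$. So Lemma \ref{expand} applies for every $s$ and $\Lambda$, and gives the expansions in every $C^n$. Their coefficients are unique, hence independent of $s$. By (\ref{L1}), $\int xv=e^{-t}\int xv_0$, which identifies $c$.

For the converse, let $T$ be any time and put
$$m_T(y)=\sup_{0\le t\le T}\int_{ye^{T-t}}^\infty v(x,t)\,{\rm d}x,\qquad y\ge1 .$$
Let $\Phi$ be smooth and convex, zero on $(-\infty,0]$ and affine on $[1,\infty)$, with $\Phi(1)=1$. Use $\phi=\Phi((xe^{t-T}-y)/\ell)$ in (\ref{L1}), drop the nonnegative term $\phi_{xx}v_x^2$, and integrate from $t$ to $T$. By (\ref{sup}), $v\le Km_T(y)^{1/3}$ on the support of $\phi$. Hence
\begin{equation}\label{back}
m_T(y+\ell)\le\frac C\ell\int_y^\infty xv(x,T)\,{\rm d}x+\frac K{\ell^4}m_T(y)^{4/3},
\end{equation}
with $K$ independent of $T$. If $v(T)$ has compact support, the first term vanishes for large $y$. Stampacchia's lemma then shows that $m_T(y)=0$ for large $y$. By reflection, $v_0$ has compact support. \qed

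\medskip
\noindent{\bf Proof of Theorem \ref{T3}:} Fix $\Lambda$ with $\max\{\lambda,1/2\}<\Lambda<k/2$, and $\eta\le\eta_*$ with $C_*\eta\le\frac12e^{-2\Lambda}$. We iterate Lemma \ref{step} with this $\eta$, with $\tau=1$, and with $\eps_j=\eps_0e^{-\Lambda(t_j-t_0)}$. We start from $Y_0=0$ at a late time $t_0$ with $\cE[v(t_0)|0]\le\eps_0^2$.

Since $t_{j+1}-t_j\ge1/2$, the corrections have total size at most $C\eta^{1-N}\eps_0$. Choose $\eps_0\le\eta^N$ so small that this forces $\|Y\|_s\le\eps_*/2$ and $\|Y\|_\infty\le\eta^2/2$ throughout. By Theorem \ref{T1}(ii) with $R=1+\eta^2/2$, we have $\cT\le Ke^{-2\Lambda t_j}$ at the $j$th step. If $t_0$ is large enough, then
$$C_*(\eta\eps_j^2+\cT/\eta)\le e^{-2\Lambda}\eps_j^2\le\eps_{j+1}^2 ,$$
so the iteration continues indefinitely.

We obtain a function $Y$ as in Lemma \ref{expand}, with $\cE[v|Y]=O(e^{-2\Lambda t})$ by Lemma \ref{stab}. By (\ref{zsup}) and Theorem \ref{T1}(ii),
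$$\tn{v-\tv}_{k/2,1}^2\le C\cE+K\int_{|x|\ge2}|x|^kv=O(e^{-2\Lambda t}).$$
Lemma \ref{expand} and (\ref{lip}) now give the expansion and the comparison with $X_{c,\beta}$. If $\Lambda>1$, then $c$ is identified from $\int x(v-\tv)=O(e^{-\Lambda t})$. If $\Lambda\le1$, any value of $c$ will do.

If $c=0$ and $\lambda\le5$, it follows that $\|Y\|_s=O(e^{-\lambda t})$. The set $[a,b]\setminus[-1,1]$ has length at most $C\|Y\|_s$, and on it $v\le\|v-\rho\|_\infty$. By (\ref{rel}), (\ref{lip}) and (\ref{zsup}), $E[v|\rho]\le C(\cE+\|Y\|_s^2)$. This proves (\ref{fast}).

Conversely, assume (\ref{fast}). By (\ref{basic}) and Chebyshev's inequality, $m_T(1)\le Ke^{-2T}$. By (\ref{back}),
$$m_T(n+1)\le Ke^{-2\lambda T}+Km_T(n)^{4/3}.$$
Hence $m_T(n)\le Ke^{-2\lambda T}$ for some $n$ independent of $T$. With the reflected bound, this gives $\int_{|x|\ge ne^T}v_0\le Ke^{-2\lambda T}$ for all $T\ge0$. So $M_\kappa(v_0)<\infty$ for $\kappa<2\lambda$. \qed

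\end{document}
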